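# Delocalization of resonance states in the open 3-disk system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Along the resonance chains of the 3-disk system, the states move back and forth between short periodic orbits, and at chain crossings they appear to sit on one orbit alone. We prove that in the semiclassical limit their Poincaré–Husimi distributions never localize completely. For strictly convex planar obstacles without eclipse, every limit of these distributions at bounded decay rate has the *whole* backward trapped set as its support. Previously only the inclusion in this set was known. Away from glancing, a ball of radius $r$ centred on this set has weight between $\exp(-Cr^{-\kappa})$ and $Cr^{1-\delta}$, where $2\delta$ is the dimension of the trapped set. The result concerns the exact wave equation at fixed geometry and has no exceptional states. It follows from a decomposition of the states into orthogonal packets of wave fronts, each of which has a Fourier spectrum with gaps on all scales.

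## 1. Introduction

The 3-disk system [1, 2] is the standard testing ground for relating quantum resonances to chaotic ray dynamics. Its spectrum obeys a fractal Weyl upper bound [3] and has a gap [4]. Much less has been proved about its states. Numerical work on open maps showed that resonance states concentrate on the backward trapped set $\Gamma$ [5, 6]. Nonnenmacher and Rubin [7] for maps, and Nonnenmacher and Zworski [8] for flows, proved that their semiclassical limits are conditionally invariant measures supported *inside* $\Gamma$. These constraints are weak, since they allow even a measure carried by a single trajectory [7]. Explicit limits are known for the Walsh-quantized baker map [7, 9]. For the 3-disk system there are extensive computations [10] and a conjectured limit [11].

Weich, Barkhofen, Kuhl, Poli and Schomerus [12] followed the states along the resonance chains of this system up to $\mathrm{Re}\,ka\approx200$, where $a$ is the disk radius. They found that the weight oscillates between the two fundamental orbits, and concluded that a chain is not the WKB quantization of one orbit. Individual states at chain crossings nevertheless appeared fully localized. They left open the regime in which higher orders of the trapped set are resolved. Later analyses of chains [13–15] concern the positions of the resonances.

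Here we treat all orders of the trapped set. We show that *every* resonance state of high wave number and bounded decay rate puts a fixed positive weight on *every* open set that meets $\Gamma$. This determines the support of all semiclassical measures, and it sharpens the conclusion of [12] from chains to individual states. We also bound the weight of small balls from both sides.

For closed chaotic surfaces, full support is due to Dyatlov, Jin and Nonnenmacher [16, 17]; a classical analogue is [18]. The quantum proofs use unitarity over logarithmic times. For a decaying state such times amplify errors by a power of $k$, and we therefore argue differently. We use iterated wave fronts as in [8, 19], but only to locate the frequencies present in the state. Sizes are controlled by orthogonality. The last step is a quantitative form of Beurling's gap theorem [20]. Unique continuation for functions with fractal spectrum is also central to the work of Bourgain and Dyatlov [21].

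Section 2 reduces the wave equation to a transfer equation for far-field amplitudes. Section 3 states the result and its consequences for chains, section 4 proves it, and section 5 concludes.

## 2. Model and methods

### 2.1. The 3-disk system and its generalizations

Let $O_1,\dots,O_J$, $J\ge3$, be disjoint compact convex obstacles in the plane, with smooth boundaries of positive curvature. We assume the no-eclipse condition
$$O_j\cap\mathrm{conv}(O_i\cup O_l)=\emptyset\qquad(i,l\ne j).\tag{1}$$
Thus no line meets three obstacles. For three disks of radius $a$ on an equilateral triangle of side $R$, this means $R/a>4/\sqrt3$, which includes the value $6$ of [12].

A resonance state is a nonzero outgoing solution of $-\nabla^2\psi=k^2\psi$ that vanishes on the obstacles. Its boundary function $u=(u_j)$ consists of the derivatives along the normals $\boldsymbol\nu$ pointing out of the $O_j$. We use Birkhoff coordinates $(q,p)$ on the boundaries. The Poincaré–Husimi distribution $H(q,p)$ is the squared overlap of $u$ with coherent states, normalized to total weight one.

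The backward trapped set $\Gamma$ consists of the points whose incoming ray has infinitely many past reflections. We write $2\delta<2$ for the Hausdorff dimension of the trapped set in these coordinates.

Fix $\gamma>0$. A *semiclassical measure* is a weak limit $\mu$ of $H\,dq\,dp$ along resonance states with
$$\mathrm{Im}\,k\ge-\gamma,\qquad h:=1/\mathrm{Re}\,k\to0 .$$
Positive constants $c,C$ may depend on the obstacles and on $\gamma$, but not on the state. We write $X\asymp Y$ for $cY\le X\le CY$, and $O(h^\infty)$ for a term smaller than every power of $h$. Norms are $L^2$ norms unless indicated, and $\|\cdot\|_I$ is the norm on $I$.

### 2.2. Transfer equation for the far-field amplitudes

Put $\mathbf n(\theta)=(\cos\theta,\sin\theta)$ and $\mathbf n^\perp=d\mathbf n/d\theta$. Let $\Theta_{ij}$ be the arc of directions of segments from $O_i$ to $O_j$. We call the pair $\ell=ij$ a *leg*.

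By (1), a line separates $O_j$ from $O_i\cup O_l$, so $\Theta_{ij}$ and $\Theta_{jl}$ are disjoint. Choose closed arcs $\Theta_\ell\subset\Theta'_\ell\subset\Theta''_\ell$, each in the interior of the next, that keep this disjointness and are shorter than $\pi$. Choose smooth cutoffs $\chi_\ell$ equal to one on $\Theta'_\ell$ and supported inside $\Theta''_\ell$.

We need two known facts about a *single* obstacle. For a wave $v$ that solves the Helmholtz equation near $O_j$, let $N_jv$ be the normal derivative of the total field when $v$ is scattered by $O_j$ alone.

**(A)** In any horizontal strip, for large $\mathrm{Re}\,k$, the cut-off outgoing resolvent of $O_j$ is holomorphic and $O(1/|k|)$ on $L^2$ [22]. With Rellich's identity this gives $\|N_jv\|\le Ch^{-1}\|v\|$, where the last norm is over a fixed neighbourhood of $O_j$.

**(B)** By Melrose and Taylor [23],
$$N_j(e^{ik\mathbf n\cdot\mathbf r})(\mathbf y)=k\,e^{ik\mathbf n\cdot\mathbf y}\eta_j(\mathbf y,\theta;k),$$
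where derivatives of $\eta_j$ of order $s$ are $O(|k|^{1+s/3})$. On compact subsets of the lit region $\mathbf n\cdot\boldsymbol\nu<0$, the function $\eta_j$ has a differentiable expansion in $1/k$ with leading term $2i\,\mathbf n\cdot\boldsymbol\nu$. On compact subsets of the shadow it is $O(h^\infty)$ with all derivatives.

Statement (B) is proved in [23] for real $k$, with the better bound $O(k^{s/3})$. By (A), each derivative of $\eta_j$ is holomorphic in arbitrarily wide strips and bounded there by a fixed power of $k$. The two-constants theorem then carries every bound and remainder estimate to $|\mathrm{Im}\,k|\le\gamma$, with a loss of less than one power of $k$.

Green's formula gives $\psi=\sum_i\psi_i$, where
$$\psi_i(\mathbf r)=\frac1{4i}\int_{\partial O_i}H_0^{(1)}(k|\mathbf r-\mathbf y|)\,u_i(\mathbf y)\,ds .$$
Since $k$ is not a resonance of $O_j$ alone, $u_j=N_j\sum_{i\ne j}\psi_i$. We define the far-field amplitudes
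$$f_{ij}(\theta)=\chi_{ij}(\theta)\int_{\partial O_i}e^{-ik\mathbf n(\theta)\cdot\mathbf y}u_i(\mathbf y)\,ds .\tag{2}$$
Sommerfeld's integral for $H_0^{(1)}$, localized at its stationary direction, shows that near $O_j$
$$\psi_i(\mathbf r)=\frac1{4\pi i}\int e^{ik\mathbf n\cdot\mathbf r}f_{ij}\,d\theta+O(h^\infty)\|u\| .$$
The integral has local norm at most $Ch^{1/2}\|f_{ij}\|$. Hence (A) gives $\|u\|\le Ch^{-1/2}\|f\|$ for small $h$, and we may normalize
$$\sum_\ell\|f_\ell\|^2=1 .$$
From (B) we obtain
$$u_j(\mathbf y)=\frac{k}{4\pi i}\sum_{i\ne j}\int e^{ik\mathbf n\cdot\mathbf y}\eta_j\,f_{ij}\,d\theta+O(h^\infty).\tag{3}$$

We insert (3) into (2) for $f_{jl}(\theta')$ and write $\mathbf n'=\mathbf n(\theta')\neq\mathbf n$. The boundary integral has two stationary points. One lies in the shadow. The other is the lit point $\mathbf P$ whose normal points along $\mathbf n'-\mathbf n$. Stationary phase gives
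$$f_{jl}=\sum_{i\ne j}T_{ijl}f_{ij}+O(h^\infty),\tag{4}$$
$$T_{ijl}f(\theta')=h^{-1/2}\chi_{jl}(\theta')\int e^{iS(\theta',\theta)/h}Q(\theta',\theta;k)f(\theta)\,d\theta,\qquad S=(\mathbf n-\mathbf n')\cdot\mathbf P .$$
The amplitude $Q$ includes the factor $e^{-S\,\mathrm{Im}\,k}$. It has uniformly bounded derivatives, and $|Q|\ge c$. The mixed derivative of $S$ does not vanish, by (8) below, so $\|T_{ijl}\|\le C$. Equation (4) is a far-field version of the monodromy equation of [3].

### 2.3. Phase space representation

The phase space of $f_\ell$ is the space of oriented lines $(\theta,\xi)$, with $\xi=-\mathbf r\cdot\mathbf n^\perp$ for $\mathbf r$ on the line. After passing to a subsequence, $f_\ell$ has a limit measure $\mu_\ell$, and $h^{1/2}u$ has a limit measure $\tilde\mu$ of mass at most $C$. We refer to [24] for these measures and for wavefront sets.

By (2), the wavefront set of $f_{ij}$ consists of lines that meet $O_i$. Let $\pi_j$ send a line meeting $O_j$ to the Birkhoff coordinates of its entry point. Non-stationary phase in (3) shows that the wavefront set of $u_j$ lies in the images under $\pi_j$ of those of the $f_{ij}$, and that no mass escapes to large $|p|$. By (1), these images are disjoint for different $i$.

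Away from $|p|=1$, (B) shows that the map $f_{ij}\mapsto h^{1/2}u_j$ is an elliptic Fourier integral operator of order zero associated with $\pi_j$. For each $p_1<1$ we thus have
$$\tilde\mu\asymp\sum_{i\ne j}(\pi_j)_*\mu_{ij}\qquad\text{on }\{|p|\le p_1\}\text{ over }\partial O_j .\tag{5}$$
Section 4.5 shows that $\tilde\mu$ has mass at least $c$, so $\mu$ is its normalization.

## 3. Results

### 3.1. Delocalization on the backward trapped set

**Theorem.** *Assume (1). For every $\gamma>0$, every semiclassical measure satisfies*
$$\operatorname{supp}\mu=\Gamma .$$
*Moreover, there is $\kappa>0$, depending only on the obstacles, with the following property. For each $\gamma>0$ and $p_0<1$ there are $C,r_0>0$ such that*
$$\exp(-Cr^{-\kappa})\le\mu\big(B(X,r)\big)\le Cr^{1-\delta}\tag{6}$$
*for all semiclassical measures $\mu$, all $X=(q,p)\in\Gamma$ with $|p|\le p_0$, and all $0<r\le r_0$.*

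The constants do not depend on $\mu$, so the theorem applies to individual states. If an open set $U$ meets $\Gamma$, there are $c_U,k_U>0$ such that
$$\int_UH\,dq\,dp\ge c_U\quad\text{for all resonance states with }\mathrm{Im}\,k\ge-\gamma,\ \mathrm{Re}\,k\ge k_U .\tag{7}$$
Indeed, a sequence of counterexamples would have a limit with $\mu(U)=0$.

The theorem excludes many conditionally invariant measures. Among them are all measures with a non-glancing atom, such as the single-trajectory measures of [7], and all measures whose past itineraries avoid some admissible finite word.

### 3.2. Consequences for resonance chains

The states of any symmetry class, such as the class $A_2$ of [12], are covered by (7). Let $\mathcal T^{(1)}_0$ and $\mathcal T^{(1)}_1$ be the parts of the first order trapped set around the two fundamental orbits. For large $\mathrm{Re}\,k$,
$$c\le\frac{\int_{\mathcal T^{(1)}_0}H}{\int_{\mathcal T^{(1)}_0\cup\mathcal T^{(1)}_1}H}\le1-c .$$
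The oscillation of the Husimi weight along a chain therefore stays a fixed distance from complete localization, even at crossings.

The same holds at every order. A cell of the trapped set of order $n$ contains a ball of radius $e^{-Cn}$ around a trapped point. By (6), its limiting weight is at least $\exp(-e^{C'n})$.

Finally, consider normalized trial functions that concentrate on a proper closed subset of $\Gamma$. An example is a WKB mode built on bounded pieces of the unstable manifolds of finitely many periodic orbits. By (7), such functions stay a positive $L^2$ distance from all normalized boundary functions of high resonances in the strip.

## 4. Wave front description of the resonance states

### 4.1. Geometry of the fronts

A real phase $\varphi$ on $\Theta''_{ij}$ describes the lines $(\theta,\varphi'(\theta))$, which focus at $\mathbf z=\varphi''\mathbf n-\varphi'\mathbf n^\perp$. We call $\varphi$ a *front* if, for each $\theta$,
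$$\mathbf z=\mathbf y-t\mathbf n\quad\text{with some }\mathbf y\in O_i,\ 0\le t\le t_0,$$
where $t_0$ is the largest radius of curvature of the obstacles. Fronts form a closed convex set. It contains the point sources $\varphi_{\mathbf y}=-\mathbf y\cdot\mathbf n$, $\mathbf y\in O_i$.

Let $m>0$ be half the radius of curvature at $\mathbf P$, multiplied by $\boldsymbol\nu\cdot\mathbf n'$. Differentiation gives
$$S_\theta=\mathbf P\cdot\mathbf n^\perp,\qquad S_{\theta'}=-\mathbf P\cdot\mathbf n'^\perp,$$
$$S_{\theta\theta}=-\mathbf P\cdot\mathbf n-m,\qquad S_{\theta\theta'}=-m,\qquad S_{\theta'\theta'}=\mathbf P\cdot\mathbf n'-m .\tag{8}$$
Thus $\partial_\theta(\varphi+S)=(\mathbf P-\mathbf y)\cdot\mathbf n^\perp$, which has opposite signs on the two sides of $\Theta_{ij}$. At a zero, the second derivative is $-(d+m)$, where $d=(\mathbf P-\mathbf z)\cdot\mathbf n\ge\operatorname{dist}(O_i,O_j)$.

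There is therefore exactly one critical point $\theta=g(\theta')$. It is nondegenerate and lies in $\Theta_{ij}$. The critical value $\varphi_+(\theta')$ focuses at $\mathbf P-\frac{md}{m+d}\mathbf n'$, so it is a front on the leg $jl$. Moreover,
$$g'=-\frac m{m+d},\qquad c\le|g'|\le\lambda<1 .\tag{9}$$
For $s\ge3$, differentiation of $\varphi_+''=S_{\theta'\theta'}+S_{\theta\theta'}g'$ gives $\varphi_+^{(s)}=(g')^s\varphi^{(s)}\circ g$ plus terms that involve only lower derivatives of $\varphi$. By induction on $s$, the iterates of a $C^\infty$-bounded family of fronts have uniformly bounded derivatives.

A *word* $w=j_0j_1\dots j_{n+1}$ is an itinerary with distinct neighbouring letters and $|w|=n$ reflections. We write $wv$ for the concatenation along a common leg, and $iw$ for $w$ with one earlier letter added. An *ending* of a word is a final subword of at least two letters.

Let $\varphi^w$ be the front propagated along $w$, and let $g_w$ map the final direction to the initial one. Since $g_w$ is a composition of uniformly smooth contractions, $|g_w^{(s)}|\le C_s|g_w'|$. Differentiating the critical value along the fronts $(1-\tau)\varphi+\tau\tilde\varphi$, with associated maps $g_{w,\tau}$, gives
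$$\tilde\varphi^w-\varphi^w=\int_0^1(\tilde\varphi-\varphi)\circ g_{w,\tau}\,d\tau .\tag{10}$$

Compare two initial fronts and two final directions. By (9) and (10), after $t$ reflections the first two derivatives of the fronts differ by $O(\lambda^t)$, and the ray directions differ by $O(\lambda^t+\lambda^{n-t})$. These errors are summable in $t$. Hence $|g_w'|\asymp\rho_w$ for a number $\rho_w$ that depends only on $w$, and $\rho_{wv}\asymp\rho_w\rho_v$.

Equation (10) now yields
$$|\partial^s(\tilde\varphi^w-\varphi^w)|\le C_s\rho_w\qquad(s\ge1).\tag{11}$$
Suppose that $\varphi$ and $\tilde\varphi$ are themselves reflections of fronts arriving from different obstacles. By (1), their lines lie in fixed disjoint compact sets, so $|\tilde\varphi'-\varphi'|\ge c$. All $g'_{w,\tau}$ have the same sign, and therefore
$$|\partial(\tilde\varphi^w-\varphi^w)|\ge c\rho_w .\tag{12}$$

The Gibbs measure associated with the dimension $\delta$ gives the word $w$ a weight $\asymp\rho_w^\delta$ [25]. Hence there are at most $C\tau^{-\delta}$ words with $\rho_w\asymp\tau$.

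### 4.2. Partial waves

Let $f_w$ be the result of applying the operators $T$ along $w$ to the amplitude of its first leg. We only use words with $\rho_w\ge h^2$. They have length $O(\log(1/h))$, and their number is bounded by a power of $1/h$. By (4),
$$f_w=\sum_if_{iw}+O(h^\infty).\tag{13}$$
To *refine to scale $\tau$* means to repeat (13) until each word first satisfies $\rho\le\tau$. The resulting words have $\rho\asymp\tau$.

Fix one point source in each obstacle, let $\varphi_w$ be its propagation along $w$, and write
$$f_w=e^{i\varphi_w/h}A_w .$$
We establish three properties. They involve a small exponent $\varepsilon>0$, which is fixed in the third.

**Regularity.** *There is $K$, independent of $s$, such that*
$$|\partial^sA_w|\le C_sh^{-K}(1+\rho_w/h)^s .\tag{14}$$

By (2), the initial amplitude is a superposition of waves $e^{i\varphi_{\mathbf y}/h}A$ with uniformly smooth $A$ and total weight $O(h^{-1/2})$. For one reflection, stationary phase gives
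$$T(e^{i\varphi/h}A)\sim e^{i\varphi_+/h}\Big(\beta\,A\circ g+\sum_{t\ge1}h^t(D_tA)\circ g\Big).\tag{15}$$
Here $D_t$ is a differential operator of order $2t$, and $|\beta|\asymp1$ on $\Theta'$. The estimates are uniform because the fronts form a precompact family.

We iterate (15) as in [8, section 4]. A run of $n$ leading-order steps has $C^s$ operator norm at most $C_s(1+n)^sC_0^n$, with $C_0$ independent of $s$. A term of order $h^t$ contains at most $t$ other steps. Its coefficient thus has $C^s$ norm at most $C_{s,t}(1+|w|)^{C_{s,t}}C_0^{|w|}$.

After truncation at order $N$, the remainders propagate with $\|T\|\le C_0$. They obey the same type of bound times $h^N$, and each derivative costs at most a factor $1/h$. Taking $N$ large shows that the propagated wave is $\exp(i\varphi_{\mathbf y}^w/h)$ times an amplitude whose derivatives are all bounded by one fixed power of $1/h$. Replacing $\varphi^w_{\mathbf y}$ by $\varphi_w$ and using (11) proves (14).

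**Orthogonality.** *For a fixed smooth $\zeta$ and $\rho_w\ge h^{1-\varepsilon/2}$,*
$$\int\zeta|f_w|^2=\sum_i\int\zeta|f_{iw}|^2+O(h^\infty).\tag{16}$$

For $i\ne i'$, refine $f_{iw}$ and $f_{i'w}$ to scale $h$. By (14), all derivatives of the resulting amplitudes are $O(h^{-K})$. By (11) and (12), each integration by parts in a cross term gains a factor $h/\rho_w\le h^{\varepsilon/2}$. This proves (16).

In particular, $\sum\|f_w\|^2\le1+O(h^\infty)$ over any family with $\rho_w\ge ch^{1-\varepsilon}$ in which no word is an ending of another. Since $\rho$ decreases geometrically when a word is extended,
$$\sum_{\tau\le\rho_w\le M\tau}\|f_w\|^2\le C(1+\log M)\qquad(\tau\ge ch^{1-\varepsilon},\ M\ge1).\tag{17}$$

**Transport.** *If $\rho_w\le Ch^{1-4\varepsilon}$ and $\rho_v\ge ch^{3\varepsilon}$, then*
$$\|A_{wv}-\beta_v\,A_w\circ g_v\|\le h^{1/2}\|f_w\|+O(h^\infty).\tag{18}$$
*Here $g_v$ and the product $\beta_v$ of leading factors are computed for the front $\varphi_w$.*

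By (14), the Fourier transform of $A_w$ is negligible beyond frequency $h^{-5\varepsilon}$. Bernstein's inequality gives
$$\|A_w\|_{C^4}\le h^{-23\varepsilon}\|f_w\|+O(h^\infty).$$
The leading term of (15) has error at most $Ch\|A\|_{C^4}$. Over $|v|\le C\varepsilon\log(1/h)+C$ steps, the total error is at most $C^{|v|+1}h^{1-23\varepsilon}\|f_w\|+O(h^\infty)$. We fix $\varepsilon$ so small that (18) follows and that $J^{|v|}\le Ch^{-1/2}$.

The factors of $\beta_v$ are uniformly smooth and are evaluated along contractions. Hence $|\beta_v|$ varies by a bounded ratio on $\Theta'$, and it is at most a constant times larger on $\Theta''$.

### 4.3. Packets with gaps in their spectrum

Let $Z_\ell$ be the refinement of the leg $\ell$ to scale $h^{1-\varepsilon}$. Split each $w\in Z_\ell$ as
$$w=w'v,\qquad\rho_v\asymp h^{3\varepsilon},\qquad\rho_{w'}\asymp h^{1-4\varepsilon}.$$
Fix $\theta_\ell\in\Theta_\ell$ and put $\theta_w=g_v(\theta_\ell)$. Let $\omega$ be a strictly positive Schwartz function with Fourier support in $[-1,1]$. For example, convolve a Gaussian with a nonnegative band-limited Schwartz function. We define the *packet*
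$$F_w(y)=\beta_v(\theta_\ell)\,\omega(y)\,A_{w'}(\theta_w+\rho_vy),\qquad y\in\mathbb R .$$

**The packets reproduce the partial waves.** The coordinate $y_w(\theta)=(g_v(\theta)-\theta_w)/\rho_v$ has $|y_w'|\asymp1$ and takes values in a fixed interval $[-y_0,y_0]$. By (18),
$$\begin{aligned}\|f_w\|_I&\le C\|F_w\|_{y_w(I)}+E_w&&(I\subset\Theta''_\ell),\\ \|F_w\|_{y_w(I)}&\le C(\|f_w\|_I+E_w)&&(I\subset\Theta'_\ell),\end{aligned}\tag{19}$$
where $E_w=h^{1/2}\|f_{w'}\|+O(h^\infty)$. Each $w'$ occurs at most $Ch^{-1/2}$ times, so (17) gives $\sum_wE_w^2\to0$.

**Their total norm is bounded:**
$$\sum_{w\in Z_\ell}\|F_w\|^2_{\mathbb R}\le C .\tag{20}$$
The reason is that large $|y|$ describes the state a few reflections earlier. For $0\le t\le|v|$, delete the last $t$ letters of $w$ and $v$ to obtain $w_t=w'v_t$. The point $\theta_w$ lies in $g_{v_t}(\Theta)$, where $\Theta$ belongs to the last leg of $v_t$. Hence $g_{v_t}(\Theta')$ contains the interval of radius $c\rho_{v_t}\ge c'\lambda^{-t}\rho_v$ around $\theta_w$. Applying (18) to $w'v_t$ gives
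$$|\beta_v(\theta_\ell)|^2\int_{|y|\le c'\lambda^{-t}}|A_{w'}(\theta_w+\rho_vy)|^2dy\le C^{t+1}\big(\|f_{w_t}\|^2+E_w^2\big).$$
For $t=|v|$ we have $w_t=w'$, and the bound holds for the integral over all of $\mathbb R$. The decay of $\omega$ now gives, for every $N$,
$$\|F_w\|^2\le C_N\sum_{t=0}^{|v|}\lambda^{Nt}C^t\big(\|f_{w_t}\|^2+E_w^2\big).$$
A given word occurs as $w_t$ at most $J^t$ times, and $ch^{1-\varepsilon}\le\rho_{w_t}\le C^{t+1}h^{1-\varepsilon}$. By (17), $\sum_w\|f_{w_t}\|^2\le CJ^t(t+1)$. Choosing $N$ large proves (20).

**Their spectrum is thin.** Refine $w'$ to scale $h$, into words $xw'$. Then $A_{w'}$ is, up to $O(h^\infty)$, the sum of the terms $e^{i\Phi_x}A_{xw'}$, where $\Phi_x=(\varphi_{xw'}-\varphi_{w'})/h$. Regard them as functions of $y$ and put $\xi_x=\partial_y\Phi_x(0)$. By (11),
$$|\partial_y^s\Phi_x|\le C_sh^{(3s-4)\varepsilon}.$$
The factor $\omega$ lets us cut off smoothly to $|y|\le h^{-\varepsilon}$, with error $O(h^\infty)$. In that region, the $s$-th derivative of $\Phi_x-\xi_xy$ is $O(h^{s\varepsilon})$ for every $s\ge1$.

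By (14), each cut-off term is therefore $e^{i\xi_xy}$ times a function whose $s$-th derivative is $O(h^{-K+s\varepsilon})$. That function has Fourier support in $[-1,1]$ up to $O(h^\infty)$. After a change of $F_w$ by $O(h^\infty)$ in $L^2$, which preserves (19) and (20), its Fourier support lies in
$$Y_w=\bigcup_x[\xi_x-2,\xi_x+2].$$

If $x\ne\tilde x$ have longest common ending $x_0$, then (11) and (12) give
$$|\xi_x-\xi_{\tilde x}|\asymp h^{-\varepsilon}\rho_{x_0}.\tag{21}$$
This implies two properties of $Y=Y_w$, with constants that depend only on the obstacles.

- **(P)** Every interval of length $L\ge L_0$ contains an interval of length $bL$ on which $\operatorname{dist}(\cdot,Y)\ge bL$.
- **(D)** Every interval of length $L\ge1$ meets $Y$ in a set of measure at most $CL^\delta$.

To see this, consider the points $\xi_x$ in the interval. We may assume there are at least two. Let $x_0$ be the longest ending shared by all of them. Some two neighbouring points have exactly this common ending. By (21), the gap between them is comparable to $h^{-\varepsilon}\rho_{x_0}$, and hence to the diameter of the whole collection. So a fixed fraction of the interval, either this gap or an end piece, is free of points. This gives (P).

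It also shows that $h^{-\varepsilon}\rho_{x_0}\le CL$. Group the points by their shortest ending $x_1x_0$ with $h^{-\varepsilon}\rho_{x_1x_0}\le1$. Each group has bounded diameter, and by the count in section 4.1 there are at most $CL^\delta$ groups. This gives (D).

### 4.4. Spreading of a single packet

Let $F\in L^2(\mathbb R)$ have Fourier support in a set $Y$ with property (P). We claim that, for $r\le2y_0$ and any centre $y_1$,
$$\|F\|_{[y_1-2r,\,y_1+2r]}\le C\|F\|_{[y_1-r,\,y_1+r]}^{\vartheta}\,\|F\|^{1-\vartheta},\tag{22}$$
where $\vartheta\in(0,1)$ depends only on $b$. The proof quantifies the Cauchy transform argument for Beurling's theorem [20].

We may assume $y_1=0$, $\|F\|=1$ and $\|F\|_{[-r,r]}\le e^{-\Lambda}$ with $\Lambda>0$. The function
$$G(\xi)=(2\pi)^{-1/2}\int_0^\infty F(y)e^{-i\xi y}dy$$
belongs to the Hardy space of the lower half plane. We first show that it is small in the gaps of $Y$:
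$$\|G\|_{\{\operatorname{dist}(\xi,Y)>d\}}\le e^{-\Lambda}+16e^{-rd/8}.\tag{23}$$
This is trivial for $rd<8$. Otherwise put $M=\lfloor rd/8\rfloor$, and let $V(y)$ be the probability density proportional to $(\sin t/t)^{2M}$, with $t=yd/(2M)$. Its Fourier support is $[-d,d]$. Comparing the regions $|t|>4$ and $|t|<1$ gives
$$\int_{|y|>r}V\le4^{1-M}\le16e^{-rd/8}.$$
The Fourier support of $(1_{y>0}*V)F$ lies within distance $d$ of $Y$. On the set in (23), $G$ is thus the transform of $(1_{y>0}-1_{y>0}*V)F$. The factor in brackets is at most one in modulus, and at most $16e^{-rd/8}$ for $|y|>r$. Plancherel's theorem proves (23).

Now put $D=8\Lambda/r$ and
$$W(\xi)=\exp\Big(\frac r8\min\{\operatorname{dist}(\xi,Y),D\}\Big).$$
For $d\le D$, the right side of (23) is at most $17e^{-rd/8}$. Hence
$$\int W|G|^2\le1+17^2\int_0^D\frac r8e^{-rt/8}\,dt\le290 .$$
Let $\mathcal P_\sigma(\xi)=\sigma/(\pi(\sigma^2+\xi^2))$ be the Poisson kernel. The Poisson inequality for $\log|G|$, followed by Jensen's inequality, gives
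$$|G(\xi-i\sigma)|^2\le e^{-(\mathcal P_\sigma*\log W)(\xi)}\,\big(\mathcal P_\sigma*(W|G|^2)\big)(\xi).\tag{24}$$

Choose $N=\lceil240\pi/b^2\rceil$, $\sigma=2^{-N}D$ and $\vartheta=2^{3-N}$, so that $r\sigma=\vartheta\Lambda$. If $\sigma<L_0$, then $\vartheta\Lambda$ is bounded and (22) is trivial. Otherwise apply (P) to the intervals $[\xi+2^j\sigma,\xi+2^{j+1}\sigma]$, $0\le j<N$. On the $j$-th of them the Poisson kernel is at least $(5\pi4^j\sigma)^{-1}$. Therefore
$$\mathcal P_\sigma*\log W\ge\frac r8\,N\,\frac{b^2\sigma}{5\pi}\ge6r\sigma .$$
Integrating (24) over $\xi$ yields
$$\int_0^{2r}|F|^2\le e^{4r\sigma}\int_0^\infty e^{-2\sigma y}|F|^2dy\le290\,e^{-2\vartheta\Lambda}.$$
The same argument for $F(-y)$ completes the proof of (22).

Let $I\subset[-y_0,y_0]$ be an interval of length at least $r$. Doubling it $\log_2(1/r)+O(1)$ times covers $[-y_0,y_0]$. With $\kappa_0=\log_2(1/\vartheta)$, iteration of (22) gives
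$$\|F\|_{[-y_0,y_0]}\le C\|F\|_I^{\alpha}\|F\|^{1-\alpha},\qquad\alpha=cr^{\kappa_0}.\tag{25}$$
The constant is independent of $r$, because the iterated prefactors multiply to at most $C^{1/(1-\vartheta)}$.

Property (D) gives a bound in the other direction. For $r\le1$, multiplication by $\omega((y-y_1)/r)$ has a Fourier kernel bounded by $Cr$ and supported in $|\xi-\xi'|\le1/r$. Its integral over $\xi'\in Y$ is $O(r^{1-\delta})$, and its integral over $\xi$ is $O(1)$. Schur's test yields
$$\|F\|^2_{[y_1-r,\,y_1+r]}\le Cr^{1-\delta}\|F\|^2 .\tag{26}$$

### 4.5. Summation over the packets

Passing to a subsequence, we find a leg $\ell_*$ with $\|f_{\ell_*}\|^2\ge J^{-2}$. For each $w\in Z_{\ell_*}$, let $I_w\subset\Theta'_{\ell_*}$ be any interval of length at least $r$. By (16), (19), (25), Hölder's inequality and (20),
$$J^{-2}-o(1)\le C\sum_w\|F_w\|_{y_w(I_w)}^{2\alpha}\|F_w\|^{2(1-\alpha)}\le C\Big(\sum_w\|f_w\|_{I_w}^2+o(1)\Big)^{\alpha}.$$
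Consequently,
$$\liminf_{h\to0}\sum_{w\in Z_{\ell_*}}\|f_w\|_{I_w}^2\ge\exp(-Cr^{-\kappa_0}).\tag{27}$$

Let $x$ be a fixed word from the leg $\ell_*$ to a leg $\ell$. Let $I\subset\Theta'_\ell$ be an interval, and let $\zeta\ge0$ be smooth and equal to one on $I$. By (16),
$$\int\zeta|f_x|^2\ge\sum_{w\in Z_{\ell_*}}\|f_{wx}\|_I^2-o(1).$$
We apply (18) to each $wx$. We then use (27) with $I_w=g_x(I)$, computed for the front $\varphi_w$. This gives
$$\liminf_{h\to0}\int\zeta|f_x|^2\ge C^{-|x|-1}\exp\big(-C(\rho_x|I|)^{-\kappa_0}\big).\tag{28}$$

It remains to locate this weight in phase space. For any fixed word $x$, the wavefront set of $f_x$ lies in the union of the graphs of $(\varphi^x_{\mathbf y})'$. These are lines reached by rays with itinerary $x$. By (12), these compact sets are disjoint for different words of equal length and equal last leg.

Together with (13), this has two consequences. First, $\mu_\ell$ dominates every limit measure of $f_x$. Second, every line in the wavefront set of $f_\ell$ has arbitrarily many past reflections, so $\operatorname{supp}\tilde\mu\subset\Gamma$.

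Take $X\in\Gamma$ with $|p|\le p_0$, and let $(\theta_0,\xi_0)$ be its incoming line, on the leg $\ell$. Choose an ending of its past itinerary with $\rho\asymp c_1r$, where $c_1$ is small. Add at most two earlier letters to obtain a word $x$ that begins with $\ell_*$.

By (11), the graphs belonging to $x$ pass within $Cc_1r$ of $(\theta_0,\xi_0)$. Their slopes are bounded. Over $|\theta-\theta_0|\le2c_1r$ they are therefore mapped into $B(X,r)$. We use (28) with $I=[\theta_0-c_1r,\theta_0+c_1r]$ and with $\zeta\le1$ supported in the doubled interval. Since $|x|=O(\log(1/r))$, equation (5) gives
$$\tilde\mu\big(B(X,r)\big)\ge\exp(-Cr^{-2\kappa_0}).$$
Applied to one fixed ball, this bounds the mass of $\tilde\mu$ from below. Thus $\mu\asymp\tilde\mu$, and the lower bound in (6) holds with $\kappa=2\kappa_0$.

The lines entering $B(X,r)$ have directions in an interval of length $Cr$. By (16), (19), (26) and (20), every $\mu_\ell$ gives such an interval weight at most $Cr^{1-\delta}$. With (5), this proves the upper bound in (6).

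Finally, let $X\in\Gamma$ be a glancing point. By (11), the derivatives of the fronts along its past converge. The limit front contains its incoming line and consists of backward trapped rays. This front has its focus behind the point of tangency, so the neighbouring rays on one side hit the obstacle transversally. Non-glancing points are thus dense in $\Gamma$. Since the support is closed, $\operatorname{supp}\mu=\Gamma$. This completes the proof of the theorem. ∎

## 5. Conclusions

We have determined the support of all semiclassical measures for strictly convex planar obstacles without eclipse. At high wave number, each state on a chain occupies every cell of the trapped set of any given order. The gaps *across* the backward trapped set become gaps in the Fourier spectrum of the wave packets, and these force the state to spread *along* that set.

Several questions remain. The constants are not numerically useful at the wave numbers of [12], where the weight on one orbit may well be small. The theorem concerns the Poincaré–Husimi distribution. It does not cover the product of left and right states also studied in [12], whose normalization needs separate control. Three disks with $R/a\le4/\sqrt3$ would require a treatment of grazing trapped rays. Finally, full support does not identify the limit measure, so the conjecture of [11] remains open.
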